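# Linear Programming and Sparsest Cuts

Claude

*Autonomous unpublished manuscript*

**Abstract.** The metric linear programming (LP) relaxation approximates the sparsest cut of an $n$-node graph within a factor $O(\log n)$, while semidefinite programming achieves $O(\sqrt{\log n})$. We study whether larger LPs can make up the difference. We show that level $r$ of the Sherali–Adams hierarchy has integrality gap $\Omega(\log n/\log r)$ for all $3\le r\le n$, and that the same bound holds for every LP relaxation with at most $n^r$ inequalities. Hence the best factor attainable by LP relaxations of polynomial size is $\Theta(\log n)$. On random regular graphs we determine the Sherali–Adams gap at every level, up to a constant factor. Finally, for every fixed $r\ge3$, we show that the worst $\ell_1$ distortion of an $n$-point metric whose $r$-point subsets embed isometrically in $\ell_1$ is $\Theta(\log n)$.

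*Key words:* sparsest cut, linear programming, Sherali–Adams hierarchy, extended formulations, metric embeddings

## 1 Introduction

In the *sparsest cut problem* we wish to split a network in two, cutting few edges relative to the number of pairs of nodes that we separate. The problem underlies divide-and-conquer algorithms for clustering, layout and routing. It has recently been shown to be NP-hard to approximate within any constant factor [21], and the best known algorithms round convex relaxations.

**The metric relaxation.** Leighton and Rao [18] replace cuts by metrics and obtain an LP with integrality gap $\Theta(\log n)$. The upper bound was extended to arbitrary demands in [4, 19].

**Semidefinite programming relaxations.** In [3], the authors prove that a semidefinite programming (SDP) relaxation has gap $O(\sqrt{\log n})$ for uniform demands. This bound is now known for arbitrary demands [8], and it is nearly tight already in the uniform case [22]. It is natural to ask whether some LP of polynomial size matches it, or at least achieves $o(\log n)$.

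**Stronger linear programming relaxations.** The standard way to strengthen an LP is the Sherali–Adams hierarchy [23]. Charikar, Makarychev and Makarychev [9] show that its gap for sparsest cut at level $r$ is

$$
\Omega\left(\max\left\{\sqrt{\frac{\log n}{\log r+\log\log n}},\ \frac{\log n}{r+\log\log n}\right\}\right). \tag{1}
$$

Lower bounds of this kind can be transferred to arbitrary LP relaxations [7, 17]; see [6] for constant-factor bounds for sparsest cut obtained by reductions. The bound (1) leaves open whether a constant level beats the metric relaxation asymptotically. It also leaves open whether level $\sqrt{\log n}$ matches the SDP.

On the positive side, the authors of [16, 20] show that high levels of the hierarchy are unexpectedly strong for maximum cut. In [16], they ask whether LPs of subexponential size can certify expansion as well as the second eigenvalue does.

**Local and global properties of metrics.** A related question, raised in [2], concerns $n$-point metrics whose $r$-point subsets all embed isometrically in $\ell_1$. In [10], the authors prove that the worst $\ell_1$ distortion of such a metric is $\Omega(\log n/(\log r+\log\log n))$ and $O(\log(2n/r))$. These bounds do not meet even for fixed $r$.

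**Our contribution.** Our starting point is an idea of Del Pia, Khajavirad and Kunisky [11], who study the metric relaxation of minimum bisection. They turn the shortest-path metric of a random graph into a feasible point, whose value is small because edges are much shorter than typical distances. We show that a suitably truncated function of the shortest-path metric remains feasible at level $r$, at the cost of only a factor $\log r$ (Theorem 2). This has three consequences.

- The gap at level $r$ is $\Omega(\log n/\log r)$ (Theorem 3). For $r\ge\log n$ this is the square of (1).
- The same bound holds for the local-global problem in $\ell_1$, and it is tight for fixed $r$ (Theorem 4).
- The same bound holds for every LP relaxation of size $n^r$ (Theorem 5). Thus the metric relaxation is optimal, up to a constant factor, among LP relaxations of polynomial size. Matching the SDP requires size $\exp(\exp(\Omega(\sqrt{\log n})))$.

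We also prove that level $r$ certifies expansion $\Omega(\lambda\log r/\log n)$ in every regular graph with spectral gap $\lambda$ (Theorem 1). This short argument adapts [16, 20]. It answers the question of [16] for regular graphs, and shows that our analysis of random regular graphs is tight at every level.

**Outline.** Section 2 defines the problem and its relaxations. Section 3 gives deterministic conditions under which the hierarchy does or does not certify expansion. Section 4 applies them to random regular graphs and derives the lower bounds. Two proofs are deferred to Section 5.

## 2 The sparsest cut problem

Let $V$ be a set of $n$ nodes. The *cut vector* of $U\subseteq V$ has $x_{uv}=1$ if exactly one of $u,v$ is in $U$, and $x_{uv}=0$ otherwise. Given nonnegative capacities $a$ and demands $b\ne0$ on pairs of nodes, let $\varphi(a,b)$ be the minimum of $a^Tx/b^Tx$ over cut vectors with $b^Tx>0$.

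An *LP relaxation* is a polyhedron $P\subseteq\mathbb R_{\ge0}^{\binom n2}$ containing all cut vectors. Its *size* is the least number of inequalities describing a polyhedron that projects linearly onto $P$. Its *gap* is the least $D$ such that

$$
a^Tx\ge\frac{\varphi(a,b)}{D}\,b^Tx\qquad\text{for all }a,b\text{ and all }x\in P .
$$

A *level-$r$ Sherali–Adams solution* assigns to each $S\subseteq V$ with $|S|\le r$ the law of a random set $U_S\subseteq S$, in such a way that $U_S\cap T$ has the law of $U_T$ whenever $T\subseteq S$. Such a solution defines a vector $x$ by

$$
x_{uv}=\mathbb P\big[\,|U_{\{u,v\}}|=1\,\big],\qquad x_{uu}=0.
$$

These vectors form an LP relaxation $P_r$ of size $n^{O(r)}$. We always take $r\ge3$, so the triangle inequalities hold on $P_r$. Moreover, for any list $v_1,\dots,v_m$ of at most $r$ nodes, every $x\in P_r$ satisfies

$$
\sum_{i,j}\alpha_i\alpha_j\,x_{v_iv_j}\le0\qquad\text{whenever }\sum_i\alpha_i=0. \tag{2}
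$$

Indeed, on a cut $U$ the left-hand side equals $-2(\sum_{i:v_i\in U}\alpha_i)^2$.

For a graph $G=(V,E)$, let $\operatorname{avg}_E(x)$ and $\operatorname{avg}_V(x)$ be the averages of $x$ over edges and over pairs of distinct nodes. Let $\varphi(G)$ and $\varphi_r(G)$ be the minima of $\operatorname{avg}_E(x)/\operatorname{avg}_V(x)$ over nonzero cut vectors and over nonzero $x\in P_r$, respectively. This is the *uniform* case of the problem.

Averaging over all cuts gives $\varphi(G)\le1$. If $G$ is regular, its *spectral gap* $\lambda$ is one minus the second largest eigenvalue of its random walk matrix. The variational characterization of $\lambda$ gives $\varphi(G)\ge\lambda/2$.

We write $\rho_G$ for the shortest-path metric of $G$. Logarithms are natural unless a base is shown.

## 3 The Sherali–Adams relaxation

### 3.1 A sufficient condition for certifying expansion

We first show that a spectral gap yields a lower bound on $\varphi_r$. Applying quadratic inequalities to stars of random walks is an idea of O'Donnell and Schramm [20].

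**Theorem 1.** *Let $G$ be a connected regular graph on $n\ge4$ nodes with spectral gap $\lambda$. For $3\le r\le n$,*

$$
\varphi_r(G)\ge\frac{\lambda\log r}{60\log n}.
$$

*Proof.* Fix a nonzero $x\in P_r$, and let $(w_t)$ be the stationary lazy random walk on $G$. Let $\Delta(t)=\mathbb E\,x_{w_0w_t}$, let $\Delta_\infty=(1-1/n)\operatorname{avg}_V(x)$, and put $\kappa(t)=1-\Delta(t)/\Delta_\infty$. The $t$-step transition probabilities differ from $1/n$ by at most $e^{-\lambda t/2}$, so

$$
|\kappa(t)|\le ne^{-\lambda t/2}. \tag{3}
$$

Suppose that $r\ge10$, and let $k=\lfloor r/2\rfloor-1$. Choose two independent uniform centers, and run $k$ independent walks of length $t$ from each. Apply (2) with coefficient $-\kappa(t)$ on the first center and $1/k$ on the endpoint of each of its walks, and with the opposite coefficients on the second star. Taking expectations gives

$$
(1-1/k)\Delta(2t)\le2\kappa(t)\Delta(t)+(1-\kappa(t))^2\Delta_\infty=(1-\kappa(t)^2)\Delta_\infty .
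$$

Hence

$$
\kappa(2t)\ge\kappa(t)^2-1/k\qquad\text{whenever }\kappa(t)^2\ge1/k. \tag{4}
$$

If $r\ge10$, let $m$ be the largest integer with $4^{2^m}\le k$. Otherwise let $m=0$. In both cases $4^{2^m}\le n$ and $2^m\ge(\log r)/5$. Set

$$
s=\left\lfloor\frac{4\log n}{\lambda2^m}\right\rfloor+1\le\frac{6\log n}{\lambda2^m},
$$

where the inequality uses $\lambda\le2$ and $2^m\le\log n$.

If $\kappa(s)\ge1/2$, then (4) and induction give $\kappa(2^js)\ge2\cdot4^{-2^j}$ for $0\le j\le m$. In particular $\kappa(2^ms)\ge2/n$, which contradicts (3). Therefore $\Delta(s)>\Delta_\infty/2$. The triangle inequality gives $\Delta(s)\le s\Delta(1)$, and so

$$
\operatorname{avg}_E(x)=2\Delta(1)\ge\frac{\Delta_\infty}{s}\ge\frac{\operatorname{avg}_V(x)}{2s}\ge\frac{\lambda\log r}{60\log n}\operatorname{avg}_V(x).\qquad\square
$$

For $r=n^\delta$, the certified bound is $\delta\lambda/60$.

### 3.2 An obstruction to certifying expansion

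Let $L$ and $N$ be positive integers. We call a graph *$(L,N)$-sparse* if it has no cycle of length at most $16L$, and each subgraph with $v\le N$ nodes has at most $(1+\frac1{12L})v$ edges.

**Theorem 2.** *There is an absolute constant $C$ with the following property. If $G$ is $(L,N)$-sparse, $r\ge3$ and $32Lr\le N$, then there is $x\in P_r$, positive on all pairs of distinct nodes, such that*

$$
x_{uv}\le\frac{C\log r}{L}\quad\text{if }\rho_G(u,v)=1,\qquad\qquad x_{uv}=\frac12\quad\text{if }\rho_G(u,v)\ge2L .
$$

We first explain the construction. On a tree, we can realize a concave function of $\rho_G$ by deleting random edges and placing each remaining component in $U$ with probability $1/2$. This is the divide-and-color model [15], and variants of it are used in [9, 12, 14]. To use it in $G$, we must suppress long-range correlations while keeping the local laws exactly consistent.

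We do so by prescribing the probabilities of the events $T\subseteq U$, which makes consistency automatic. When computing such a probability, we ignore long paths that neither branch nor meet $T$. The main task is to prove that the resulting local laws are nonnegative.

In what follows, subgraphs have no isolated nodes. Let $T\subseteq V$, and let $A$ be a subgraph.

- $A$ is *$T$-reduced* if all its nodes of degree one are in $T$.
- An *anchor* of $A$ is a node of $A$ that is in $T$ or has degree at least three.
- A path in $A$ is *$T$-bare* if none of its inner nodes is an anchor.

The edges of a $T$-reduced graph split into *threads* and *free cycles*. A thread is a path or cycle that starts and ends at an anchor and has no anchor in between. A free cycle is a component without anchors.

We use the following observation repeatedly.

> $(*)$ If a $T$-reduced subgraph of $A$ contains an edge of a $T$-bare path or of a thread of $A$, then it contains the whole path or thread.

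In particular, a path that is $T$-bare in the union of two $T$-reduced graphs is $T$-bare in one of them. The next lemma is a closure argument in the style of [1].

**Lemma 1.** *Under the assumptions of Theorem 2, let $|S|\le r$. Consider the $S$-reduced subgraphs with at most $N$ nodes and no $S$-bare path of length $2L$. One of them, $H(S)$, contains all the others. It has at most $8L|S|$ edges, at most $4|S|$ threads, and no free cycle.*

*Proof.* Take such a subgraph, with $v$ nodes, $e$ edges and $t$ threads. By the girth assumption it has no free cycle, and $e\le2Lt$.

Summing $\deg-2$ over its nodes shows that at most $|S|+2(e-v)$ of them have degree at least three. Since $t$ equals $e-v$ plus the number of anchors, sparsity gives

$$
t\le2|S|+3(e-v)\le2|S|+\frac e{4L}.
$$

Hence $e\le8L|S|$ and $t\le4|S|$. The union of two such subgraphs therefore has at most $32L|S|\le N$ nodes, and by $(*)$ it is again such a subgraph. $\square$

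Ignoring all bare paths beyond a fixed length would introduce a $\log L$ term in our estimates. We avoid it by making the cutoff random.

**Lemma 2.** *There is a random family of paths of $G$, called* blockers*, with the following properties.*

1. *Every blocker has length in $(L,2L]$, and no blocker contains another.*
2. *Every path of length $2L$ contains a blocker.*
3. *Any $j$ distinct paths are all blockers with probability at most $\big((30j)^3/L^2\big)^j$.*

*Proof.* Give a path of length $\ell\in(L,2L]$ the index $i=2L+1-\ell$, and select it independently with probability $\min\{1,L/i^3\}$. The blockers are the selected paths with no selected proper subpath. Every path of length $2L$ is selected, so the first two properties hold.

For the third, we may assume that the $j$ paths have lengths in $(L,2L]$ and that none contains another. Let $i$ be their least index. If $i\ge L/3$, each of them is selected with probability at most $27/L^2$, and we are done.

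Otherwise, a path of index $i$ has at least $i^2$ proper subpaths with index in $[2i,3i]$. The probability that none of these is selected is at most $e^{-L/(27i)}$. With $y=L/i$, the required probability is therefore at most

$$
(L/i^3)^je^{-y/27}=L^{-2j}y^{3j}e^{-y/27}\le L^{-2j}(81j/e)^{3j}.\qquad\square
$$

Fix an integer $h$ with $1\le h\le L$. Declare each edge *closed* with probability $1/h$ and *open* otherwise, independently of the other edges and of the blockers.

A subgraph is *$T$-admissible* if it is $T$-reduced and has no $T$-bare blocker. By $(*)$, unions of $T$-admissible subgraphs are $T$-admissible. If $T\subseteq S$ and $|S|\le r$, then every $T$-admissible subgraph with at most $N$ nodes lies in $H(S)$, by Lemmas 1 and 2.

Thus, for $|T|\le r$, there is a largest open $T$-admissible subgraph with at most $N$ nodes. Let $c(T)$ be the number of classes into which connectivity in this subgraph divides $T$, where a node outside the subgraph forms a class by itself. Define

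$$
m(T)=\mathbb E\,2^{-c(T)}. \tag{5}
$$

**Proposition 1.** *There is an absolute constant $C_0\ge1$ such that, if $L/h\ge C_0\log r$, then for every $S$ with $|S|\le r$ there is a random set $U_S\subseteq S$ satisfying $\mathbb P[T\subseteq U_S]=m(T)$ for all $T\subseteq S$.*

We prove Proposition 1 in Section 5.1.

*Proof of Theorem 2.* If $L<C_0\log r$, a uniformly random cut gives the result. Otherwise, take $h=\lfloor L/(C_0\log r)\rfloor$. The probabilities $\mathbb P[T\subseteq U]$ determine the law of a random set $U$, and (5) does not depend on $S$. Hence the laws in Proposition 1 form a level-$r$ solution.

Let $T=\{u,v\}$. By Lemma 1, a nonempty $T$-admissible subgraph with at most $N$ nodes has at most $16L$ edges, and so it is acyclic. It is therefore a path from $u$ to $v$ containing no blocker, and its length is less than $2L$. By the girth assumption, $G$ has at most one such path.

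Let $p_{uv}$ be the probability that this path exists and is open. Then $m(\{u\})=1/2$ and $m(\{u,v\})=(1+p_{uv})/4$, so $x_{uv}=(1-p_{uv})/2>0$. In particular,

$$
x_{uv}=\frac{1-(1-1/h)^{\rho_G(u,v)}}2\quad\text{if }\rho_G(u,v)\le L,\qquad x_{uv}=\frac12\quad\text{if }\rho_G(u,v)\ge2L .
$$

On an edge this gives $x_{uv}=1/(2h)\le C_0\log r/L$. $\square$

## 4 Random regular graphs

Fix $d\ge3$, and let $\mathcal G_{n,d}$ be the uniform distribution on simple $d$-regular graphs with $n$ nodes, where $dn$ is even. An event holds *with high probability* if its probability tends to one as $n\to\infty$. The following standard estimate is proved in Section 5.2.

**Proposition 2.** *There is $c=c(d)>0$ such that the following holds with $L=\lfloor c\log n\rfloor$. With high probability, $G\sim\mathcal G_{n,d}$ becomes $(L,\lfloor\sqrt n\rfloor)$-sparse after the deletion of at most $\sqrt n$ edges, and every ball of radius $2L$ has at most $\sqrt n$ nodes.*

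### 4.1 The gap of the Sherali–Adams relaxation

**Theorem 3.** *With high probability, $G\sim\mathcal G_{n,d}$ satisfies*

$$
\varphi(G)=\Theta(1)\qquad\text{and}\qquad\varphi_r(G)=\Theta\left(\frac{\log r}{\log n}\right)\quad\text{for all }3\le r\le n,
$$

*with constants depending only on $d$. Moreover, for each such $r$ there is $x\in P_r$, positive on all pairs of distinct nodes, with*

$$
\operatorname{avg}_E(x)=O\left(\frac{\log r}{\log n}\right),\qquad\operatorname{avg}_V(x)\ge\frac14. \tag{6}
$$

*Proof.* By Friedman's theorem [13], the spectral gap is at least $1-2\sqrt{d-1}/d-o(1)$ with high probability. This gives the estimate for $\varphi(G)$ and, by Theorem 1, the lower bound on $\varphi_r(G)$. It remains to prove (6).

If $32Lr>\lfloor\sqrt n\rfloor$, then $\log r=\Omega(\log n)$, and a uniformly random cut suffices. Otherwise, apply Theorem 2 to the sparse subgraph given by Proposition 2. The deleted edges contribute $O(n^{-1/2})$ to $\operatorname{avg}_E(x)$. All but an $O(n^{-1/2})$ fraction of the pairs have $x_{uv}=1/2$. $\square$

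**Theorem 4.** *For all sufficiently large $n$ and all $3\le r\le n$, there is an $n$-point metric whose $r$-point subsets embed isometrically in $\ell_1$, and whose $\ell_1$ distortion is $\Omega(\log n/\log r)$.*

*Proof.* Take $d=4$ and the metric $x$ in (6). On any $r$ points it is a convex combination of cut vectors, and hence an $\ell_1$ metric.

Suppose that an $\ell_1$ metric $y$ satisfies $x/D\le y\le x$. Since $y$ is a nonnegative combination of cut vectors,

$$
\operatorname{avg}_E(x)\ge\operatorname{avg}_E(y)\ge\varphi(G)\operatorname{avg}_V(y)\ge\frac{\varphi(G)}{4D}.
$$

The claim follows from Theorem 3. $\square$

### 4.2 The gap of general LP relaxations

For a nonnegative function $f$ on $\{0,1\}^p$, let $\deg_+(f)$ be the least $k$ such that $f$ is a sum of nonnegative functions of at most $k$ variables each. We use the following case of the lifting theorem of Kothari, Meka and Raghavendra.

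**Proposition 3** ([17]). *There are constants $c_1,C_1>0$ such that, for every integer $\ell\ge C_1\log p$, there is a map $\gamma:[2^\ell]\times[2^\ell]\to\{0,1\}$ with the following property. If $f\ge0$ has degree at most two and mean one on $\{0,1\}^p$, then the matrix*

$$
M(y,z)=f\big(\gamma(y_1,z_1),\dots,\gamma(y_p,z_p)\big),\qquad y,z\in[2^\ell]^p,
$$

*has nonnegative rank at least $2^{c_1\ell(\deg_+(f+1/p)-16)}$.*

**Theorem 5.** *There is an absolute constant $c>0$ such that, for all sufficiently large $n$ and all $3\le r\le n$, every LP relaxation on $n$ nodes of size at most $n^r$ has gap at least $c\log n/\log r$.*

*Proof.* Let $P$ be such a relaxation. We may assume that its gap $D$ is finite, and we have $D\ge1$.

Set $\ell=\lfloor\frac12\log_2n\rfloor$ and $p=\lfloor n^\delta\rfloor$, where the constant $\delta>0$ is small enough that $\ell\ge C_1\log p$ and $p2^\ell\le n$. Choose an integer $r'=O(r)$ with $2^{c_1\ell(r'-16)}>n^r+1$. If $r'>p$, then $\log r=\Omega(\log n)$ and there is nothing to prove. So assume that $r'\le p$.

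Let $G$ be a $4$-regular graph on $p$ nodes satisfying Theorem 3. Put $\theta=\varphi(G)/(2D)$ and

$$
F=\operatorname{avg}_E-\theta\operatorname{avg}_V .
$$

As a function of a cut of $G$, $F$ is nonnegative, has degree at most two, and has mean $(1-\theta)/2\in[1/4,1/2]$. Let $f$ be $F$ divided by its mean.

Identify $[p]\times[2^\ell]$ with a subset of the $n$ nodes. For each $y$, place a copy of $G$ on the nodes $(i,y_i)$, with equal demands between these nodes and no other demand. The inequality $F\ge0$ for this copy is valid on $P$. Its slack at the cut $\{(i,\alpha):\gamma(\alpha,z_i)=1\}$ is $M(y,z)$ times the mean of $F$.

By Farkas' lemma, the slack of a valid inequality is a nonnegative combination of the constant $1$ and the slacks of the at most $n^r$ inequalities of the extended formulation. As in [24], it follows that $M$ has nonnegative rank at most $n^r+1$. Proposition 3 now gives $\deg_+(f+1/p)\le r'$.

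A level-$r'$ solution defines a linear functional on polynomials of degree at most $r'$. This functional is nonnegative on nonnegative functions of at most $r'$ variables. Applying it to $f+1/p$, with the solution in (6), gives

$$
\frac\theta4\le\operatorname{avg}_E(x)+\frac1p=O\left(\frac{\log r}{\log n}\right).
$$

Since $\varphi(G)=\Omega(1)$, the theorem follows. $\square$

Together with the upper bound of [4, 19], Theorem 5 settles the case of polynomial size. When $r$ grows with $n$, we have matching bounds on random regular graphs, but we do not prove that $P_r$ has gap $O(\log n/\log r)$ on every instance. We also note that the demands in Theorem 5 are uniform on a subset of the nodes, whereas those in Theorem 3 are uniform on all nodes.

## 5 Technical proofs

### 5.1 Proof of Proposition 1

We write the prescribed law as the divide-and-color law on $H=H(S)$ plus signed corrections. We then show that, at every outcome, the corrections together are no larger than the main term.

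**Step 1: notation.** Put $K=L/h$. Cut each thread of $H$ into as few paths of length at most $h$ as possible, and call these paths *stretches*. By Lemma 1, their number is at most

$$
4r+8rK\le R:=12rK .
$$

Let $X$ consist of $S$ and the endpoints of all stretches. For $T\subseteq X$, every $T$-reduced subgraph of $H$ is a union of stretches.

Let $\omega$ be the set of stretches all of whose edges are open. Each stretch $s$, of length $|s|$, is missing from $\omega$ independently, with probability

$$
q_s=1-(1-1/h)^{|s|}\ge\frac{|s|}{2h}. \tag{7}
$$

For a set $\eta$ of stretches, the *clusters* of $\eta$ are the classes of $X$ under connectivity in $\eta$. Let $u_\eta$ be the uniform law on unions of clusters. For $T\subseteq X$, define:

- the *hull*, the largest $T$-reduced subgraph of $\eta$;
- the *core*, the largest $T$-admissible subgraph of $\eta$;
- $g_\eta(T)=2^{-i}$, where $i$ is the number of classes of $T$ under connectivity in $\eta$, or equivalently in the hull;
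- $f_\eta(T)=2^{-j}$, where $j$ is the number of classes of $T$ under connectivity in the core.

Then $m(T)=\mathbb E f_\omega(T)$ for $T\subseteq S$.

For a function $\psi$ on subsets of $X$, put

$$
\widehat\psi(B)=\sum_{B\subseteq T\subseteq X}(-1)^{|T\setminus B|}\psi(T),
$$

so that $\psi(T)=\sum_{B\supseteq T}\widehat\psi(B)$. If $\psi(T)=\mathbb P[T\subseteq U]$ for a random set $U$, then $\widehat\psi$ is the law of $U$. In particular $\widehat{g_\eta}=u_\eta$.

Let $\mu=\mathbb E\,u_\omega$. We will prove that

$$
\big|\mathbb E\widehat{f_\omega}(B)-\mu(B)\big|\le\mu(B)\qquad\text{for all }B\subseteq X. \tag{8}
$$

It follows that $\mathbb E\widehat{f_\omega}$ is nonnegative. Its total mass is $\mathbb E f_\omega(\emptyset)=1$. Intersecting a random set with this law with $S$ then proves the proposition.

**Step 2: a recursion.** Fix the blockers, and consider only paths in $H$. A *link* is an oriented path containing exactly two blockers, one as an initial segment and the other as a final segment. Removing the first and last edges of a link leaves no blocker, so a link has length at most $2L+1$. A *test path* is an oriented blocker or a link.

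For a test path $Q$, let $I_Q^\eta(T)$ be the indicator that $Q$ is a $T$-bare path of the hull. For an oriented blocker $P$, let

$$
J_P^\eta=I_P^\eta-\sum_{Q\text{ a link ending with }P}I_Q^\eta . \tag{9}
$$

If $P$ is bare in the hull, extend it backwards along its thread or free cycle until it contains a second blocker. If this is possible, the result is the unique bare link ending with $P$. On a free cycle it is always possible. Hence $J_P^\eta(T)$ is the indicator that $P$ is the first blocker on a thread of the hull, when that thread is traversed in the direction of $P$.

For a set $\mathcal K$ of oriented blockers, let $\eta-\mathcal K$ be obtained from $\eta$ by deleting the stretch containing the last edge of each member of $\mathcal K$. We claim that

$$
f_\eta=g_\eta+\sum_{\mathcal K\ne\emptyset}(-1)^{|\mathcal K|}\Big(\prod_{P\in\mathcal K}J_P^\eta\Big)\big(g_\eta-f_{\eta-\mathcal K}\big). \tag{10}
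$$

To see this, fix $T$ and let $\mathcal L=\{P:J_P^\eta(T)=1\}$.

If $\mathcal L$ is empty, no thread of the hull contains a blocker. The hull without its free cycles is then admissible, so $f_\eta(T)=g_\eta(T)$.

If $\mathcal L$ is nonempty, then by $(*)$ the core uses no edge of a thread that contains a blocker. Hence $f_{\eta-\mathcal K}(T)=f_\eta(T)$ for all $\mathcal K\subseteq\mathcal L$. The signs of the nonempty subsets of $\mathcal L$ sum to $-1$, which proves (10).

Each nonzero term of (10) deletes a stretch, so the recursion terminates. Iterating it gives

$$
f_\omega-g_\omega=\sum_{t\ge1}\ \sum_{\mathcal K_1,\dots,\mathcal K_t\ne\emptyset}\pm\Big(\prod_{i=1}^t\prod_{P\in\mathcal K_i}J_P^{\eta_{i-1}}\Big)\big(g_{\eta_{t-1}}-g_{\eta_t}\big), \tag{11}
$$

where $\eta_0=\omega$ and $\eta_i=\eta_{i-1}-\mathcal K_i$.

Discard the terms whose product vanishes for every $T$. Consider a remaining term, let $k=\sum_i|\mathcal K_i|$, and fix $T$ at which its product equals one. A thread carries at most two members of $\mathcal K_i$, one in each direction. Once one of its stretches is deleted, $(*)$ shows that none of its edges appears in a later hull. Hence the $k$ blockers lie on at least $k/2$ pairwise edge-disjoint threads. Consequently $k\le2R$, and the blockers cover at least $kL/2$ edges.

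Now expand each factor by (9). This produces lists $\mathbf Q=(Q_1,\dots,Q_k)$ of test paths. Call a list *good* if $k\le2R$ and its paths cover at least $kL/2$ edges. Every list that arises is good, and each arises from at most $2^k$ divisions into sets $\mathcal K_1,\dots,\mathcal K_t$.

For a list $\mathbf Q$, let $Z$ be the set of stretches sharing an edge with some $Q_i$. Let $Y\subseteq Z$ be the set of stretches containing a first or last edge of some $Q_i$. Then $|Y|\le2k$, and every $\eta_i$ satisfies $\omega\setminus Y\subseteq\eta_i\subseteq\omega$. The corresponding terms vanish unless $Z\subseteq\omega$.

**Step 3: bounding one term.** Let $Q$ be a test path with $I_Q^\eta$ not identically zero. The stretches sharing an edge with $Q$ form a path $\bar Q$ in $\eta$, by the girth assumption. Moreover, $Q$ is bare exactly when $\bar Q$ is.

Since $Q$ is longer than $h$, the two end stretches of $\bar Q$ are distinct. Delete them from $\eta$. Let $X_0$ be the resulting cluster that contains the inner nodes of $\bar Q$ lying in $X$, and let $X_1,X_2$ be the clusters containing the two ends of $\bar Q$.

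The component of $X_0$ is a tree, and $X_0\ne X_1,X_2$. Otherwise some path would leave $\bar Q$ at an inner node and lead to a cycle or back to $\bar Q$. Any hull containing $\bar Q$ would contain this path too, so $\bar Q$ could never be bare.

It follows that $\bar Q$ is bare in the hull if and only if both of the following hold:

- $T$ avoids $X_0$;
- either $X_1=X_2$, or each of the components of $X_1$ and $X_2$ contains a cycle or a node of $T$.

Thus $I_Q^\eta(T)$ is $\mathbf 1[T\cap X_0=\emptyset]$ times at most two factors of the form $1-\mathbf 1[T\cap X_i=\emptyset]$.

Expanding these factors, we find that a good list of length $k$ contributes to (11) a signed sum of at most $2\cdot8^k$ functions of the form

$$
\psi(T)=g_\eta(T)\,\mathbf 1[T\cap W=\emptyset].
$$

Here $\omega\setminus Y\subseteq\eta\subseteq\omega$, and $W$ is a union of clusters of $\omega\setminus Y$, each of which contains an endpoint of a stretch in $Y$.

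The transform $\widehat\psi$ is the law of the set obtained by sampling from $u_\eta$ and removing $W$. This set is a union of clusters of $\omega\setminus Y$. At most $2|Y|\le4k$ of these clusters touch $Y$, and each of the others is included independently with probability $1/2$. Hence $0\le\widehat\psi\le16^ku_{\omega\setminus Y}$. We conclude that

$$
\big|\widehat{f_\omega}(B)-u_\omega(B)\big|\le\sum_{k\ge1}2\cdot128^k\sum_{\substack{\mathbf Q\text{ good}\\ \text{of length }k}}\mathbf 1[Z\subseteq\omega]\,u_{\omega\setminus Y}(B). \tag{12}
$$

**Step 4: averaging over the open edges.** Sample $\omega$, and then sample $U$ from $u_\omega$. Thus $U$ has law $\mu$.

Deleting a stretch creates at most one new cluster, so $u_{\eta\setminus\{s\}}(B)\ge u_\eta(B)/2$. Therefore, conditionally on $U=B$ and on the states of all other stretches, $s$ is missing from $\omega$ with probability at least $q_s/2$. For a good list of length $k$, this gives

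$$
\begin{aligned}
\mathbb E_\omega\big[\mathbf 1[Z\subseteq\omega]\,u_{\omega\setminus Y}(B)\big]
&=\Big(\prod_{s\in Y}\frac{1-q_s}{q_s}\Big)\,\mathbb P\big[Y\cap\omega=\emptyset,\ Z\setminus Y\subseteq\omega,\ U=B\big]\\
&\le\mu(B)\prod_{s\in Y}q_s^{-1}\prod_{s\in Z\setminus Y}(1-q_s/2)\\
&\le\mu(B)\,e^{k/2-kK/8}\prod_{s\in Y}q_s^{-1}.
\end{aligned} \tag{13}
$$

The last line uses (7) and the fact that the stretches in $Z\setminus Y$ have total length at least $kL/2-2kh$.

**Step 5: averaging over the blockers.** For a path $P$ in $H$ of length in $(L,2L]$, let $\beta(P)=q_s^{-1}q_{s'}^{-1}$, where $s$ and $s'$ contain its two end edges. By the girth assumption, $P$ is determined by these edges. Hence (7) gives

$$
\sum_P\beta(P)\le\Big(\sum_s\frac{|s|}{q_s}\Big)^2\le(2hR)^2\le4L^2R^2 .
$$

A good list of length $k$ involves $j\le2k\le4R$ distinct blockers, and $\prod_{s\in Y}q_s^{-1}$ is at most the product of their weights $\beta$. A test path is determined by its ordered pair of endpoints, which are endpoints of its blockers. So a given set of $j$ blockers supports at most $(2j)^{2k}\le(8R)^{2k}$ lists.

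Put $\Xi=4\cdot120^3R^5$. By Lemma 2,

$$
\mathbb E\sum_{\substack{\mathbf Q\text{ good}\\ \text{of length }k}}\ \prod_{s\in Y}q_s^{-1}
\le(8R)^{2k}\sum_{j=1}^{2k}\Big(\frac{(120R)^3}{L^2}\cdot4L^2R^2\Big)^j
\le2(8R\,\Xi)^{2k}. \tag{14}
$$

Combining (12), (13) and (14), we obtain an absolute constant $C'$ such that

$$
\big|\mathbb E\widehat{f_\omega}(B)-\mu(B)\big|\le\mu(B)\sum_{k\ge1}\big(C'R^{12}e^{-K/8}\big)^k .
$$

Since $R=12rK$, the ratio of this series is $O(r^{12}e^{-K/16})$. It is at most $1/2$ when $K\ge C_0\log r$ and $C_0$ is large enough. This proves (8). $\square$

### 5.2 Proof of Proposition 2

We work in the configuration model. For fixed $d$, it produces a simple graph with probability bounded away from zero, and conditioning on this event gives $\mathcal G_{n,d}$ [5]. For large $n$, any $m\le3\sqrt n$ specified pairs of nodes are all adjacent with probability at most $(2d/n)^m$.

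Let $v\le\sqrt n$ and $m=\lfloor(1+\frac1{12L})v\rfloor+1$. The expected number of subgraphs with $v$ nodes and $m$ edges is at most

$$
\Big(\frac{en}v\Big)^v\Big(\frac{ev^2}{2m}\Big)^m\Big(\frac{2d}n\Big)^m
\le(e^2d)^v\Big(\frac{edv}n\Big)^{m-v}
\le(e^2d)^v\,n^{-(m-v)/3}.
$$

We have $m-v\ge\max\{1,v/(12L)\}$. So the last expression is at most $n^{-1/6}\big(e^2d\,e^{-1/(72c)}\big)^v$, which is at most $n^{-1/6}2^{-v}$ for small $c$. Summing over $v$ shows that the required bound on edges holds with high probability.

The expected number of edges on cycles of length between $3$ and $16L$ is at most $\sum_{\ell\le16L}(2d)^\ell$. For small $c$, this is at most $n^{1/3}$. By Markov's inequality, with high probability there are at most $\sqrt n$ such edges, and we delete them all.

Finally, a ball of radius $2L$ has at most $d^{2L+1}\le\sqrt n$ nodes when $c$ is small. $\square$
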